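\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\he}[1]{\mathbb H^{#1}}
\newcommand{\hc}[1]{\mathbb H_{\mathbb C}^{#1}}
\newcommand{\g}{\mathfrak g}
\newcommand{\mc}{\mathcal}
\newcommand{\supp}{\operatorname{supp}}

\title[H\"older rigidity in complex Heisenberg groups]
{Differential forms and H\"older rigidity in complex Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Pansu's theorem, Lipschitz maps between Carnot groups are differentiable almost everywhere. H\"older maps need not be differentiable anywhere, and Gromov asked for which exponents two Carnot--Carath\'eodory spaces are H\"older homeomorphic. We prove that a homeomorphism between complex contact manifolds of dimension $2n+1$ which is H\"older continuous with exponent $\alpha>(n+1)/(n+2)$ is holomorphic or antiholomorphic and preserves the contact structures. An analogous result holds above $2/3$ for holomorphic distributions with injective Levi map. Thus, in these ranges, the H\"older classification is the holomorphic one. The proof uses Rumin's complex. It applies to all maps satisfying a topological nondegeneracy condition, and for such maps the exponent $2/3$ is optimal.
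\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A bracket-generating distribution on a manifold defines a Carnot--Carath\'eodory distance. Gromov's H\"older equivalence problem \cite{Gromov} asks for which $\alpha$ there is a locally $\alpha$-H\"older homeomorphism from one such space onto another. For bi-Lipschitz maps of Carnot groups, the differential of \cite{Pansu89} reduces the question to algebra. Below exponent $1$ there is no differential to work with. We shall show that, for large families of holomorphic distributions, a H\"older homeomorphism is nevertheless smooth as soon as $\alpha$ exceeds an explicit constant smaller than $1$.

\subsection{The Euclidean theory}

Most work on the problem concerns maps with Euclidean source. Let $\he n$ be the real Heisenberg group of dimension $2n+1$. Every diffeomorphism $\R^{2n+1}\to\he n$ is locally $1/2$-H\"older, and Gromov proved that an $\alpha$-H\"older homeomorphism must satisfy
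\begin{equation}\label{gromov}
\alpha\le\frac{n+1}{n+2}.
\end{equation}
Proofs by integration of differential forms along H\"older maps are given by Balogh, Kozhevnikov \& Pansu \cite{BKP} and by Haj{\l}asz, Mirra \& Schikorra \cite{HMS}; see also \cite{Pansu20}. Z\"ust \cite{Zust} showed that for $\alpha>2/3$ an $\alpha$-H\"older map from a disc to $\he1$ factors through a tree. Below $2/3$ the situation is quite different.

\begin{theorem}[Wenger \& Young \cite{WY}]\label{WY}
Let $0<\alpha<2/3$.
\begin{itemize}
\item[i)] The $\alpha$-H\"older maps from a compact metric space to $\he1$ are dense among the continuous maps.
\item[ii)] There is a proper, locally $\alpha$-H\"older map $\R^3\to\he1$ of degree one.
\end{itemize}
\end{theorem}

The obstructions behind \eqref{gromov} compare a weight in the target with a smaller one in the source. They do not distinguish two spaces with the same weights, and they say nothing about the H\"older homeomorphisms of a single space.

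\subsection{The Heisenberg setting}

In Rumin's complex of $\he n$ \cite{Rumin94}, forms of degree $p$ have weight $p$ if $p\le n$ and weight $p+1$ if $p>n$. This jump accounts for \eqref{gromov}. It also accounts for the exceptional exponent in the middle-degree Gagliardo--Nirenberg inequalities of Baldi, Franchi \& Pansu \cite{BFP}, whose proof rests on the injectivity of the symbol of Rumin's differential.

In the complex Heisenberg group $\hc n$ the jump has a stronger effect. In degree $n+1$, the only Rumin forms of weight $n+2$ are those of types $(n+1,0)$ and $(0,n+1)$. For them, being closed is an overdetermined elliptic system. A H\"older map therefore produces holomorphic forms on its source, and we shall recover the map from these forms.

For differentiable maps, holomorphy is known. Reimann \& Ricci \cite{RR} proved it for sufficiently smooth contact maps of $\hc1$. Kleiner, M\"uller \& Xie \cite{KMX} proved it in $\hc n$ for quasiconformal maps, and for Sobolev maps with supercritical exponent and invertible Pansu differential. They also obtained a splitting theorem for products. Their method, which inspired ours, pulls forms back by the Pansu differential and separates them by type and weight.

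Recall that the Levi map of a holomorphic distribution $H\subset TM$ is the map $\bigwedge^2_\C H\to TM/H$ induced by the bracket. It is injective for nonintegrable distributions of rank $2$, at generic points, and for generic distributions of rank $r$ in dimension at least $r(r+1)/2$. Our main result is the following.

\begin{theorem}\label{main}
Let $M$, $M'$ be connected complex manifolds with holomorphic bracket-generating distributions $H$, $H'$. Let $f:M\to M'$ be a homeomorphism which is locally $\alpha$-H\"older for the Carnot--Carath\'eodory distances. Assume one of the following:
\begin{itemize}
\item[i)] $H$ and $H'$ are contact structures, $\dim_\C M=2n+1$, and $\alpha>\frac{n+1}{n+2}$;
\item[ii)] $H'$ has rank at least $2$, its Levi map is injective at some point, and $\alpha>\frac23$;
\item[iii)] $M'$ is an open subset of a free complex nilpotent group of rank at least $2$ and step $s\ge2$, and $\alpha>\frac2{s+1}$.
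\end{itemize}
Then $f$ is biholomorphic or antibiholomorphic. If $\alpha>1/2$, as is always the case in {\rm i)} and {\rm ii)}, then $df(H)\subset H'$; in particular $f$ is locally Lipschitz.
\end{theorem}

Nothing is assumed about $f^{-1}$ except continuity. In iii) the exponent can be as small as we please. We know of no earlier result in which a H\"older condition with exponent below $1$ forces a homeomorphism of Carnot--Carath\'eodory spaces to be smooth.

\begin{corollary}\label{cor}
\begin{itemize}
\item[i)] Let $\frac{n+1}{n+2}<\alpha\le1$. Two connected complex contact manifolds of dimension $2n+1$ are locally $\alpha$-H\"older homeomorphic if and only if they are isomorphic up to complex conjugation. The $\alpha$-H\"older homeomorphisms of the contact manifold $\C P^{2n+1}$ form the group generated by $PSp_{2n+2}(\C)$ and conjugation.
\item[ii)] Let $G$, $G'$ be complex Carnot groups of the same rank $r\ge2$ with injective Levi maps. If an open subset of $G$ is $\alpha$-H\"older homeomorphic to an open subset of $G'$ for some $\alpha>2/3$, then $G$ and $G'$ are isomorphic real Carnot groups. In particular, there are uncountably many Carnot groups with the same growth vector, no two of which are H\"older homeomorphic with an exponent above $2/3$.
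\end{itemize}
\end{corollary}

Injectivity of $f$ enters only through a condition that is open in the $C^0$ topology (Definition \ref{essential}). For maps satisfying it, the exponent $2/3$ in $\hc1$ is optimal (Proposition \ref{optimal}). We do not prove that the exponents of Theorem \ref{main} are optimal for homeomorphisms.

Section \ref{notations} fixes the notations, and Section \ref{rumin} gives the version of Rumin's construction that we need. In Section \ref{af} we pull back forms by H\"older maps. Section \ref{algebraic} recovers the map from the pulled-back forms, and Theorem \ref{main} is proved in Section \ref{proof}. Section \ref{final} treats optimality and two applications to real distributions. H\"older homeomorphisms of $\he n\times\he n$ split, and there are real distributions of rank $4$ in dimension $6$, generic in an open class, which are not H\"older equivalent to their tangent cone above $2/3$.

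\section{Notations and definitions}\label{notations}

A \emph{real} (respectively \emph{complex}) \emph{Carnot--Carath\'eodory manifold} is a smooth (complex) manifold $M$ with a smooth (holomorphic) bracket-generating subbundle $H\subset TM$. A complex one is in particular a real one. We denote by $d(x,y)$ the distance obtained by minimizing the length of horizontal curves. Up to locally bounded factors it does not depend on the auxiliary Riemannian metric. Forms have complex coefficients, and $\omega|_H$ is the restriction of $\omega$ to horizontal vectors.

The groups $\he n$ and $\hc n$ are $\R^{2n+1}$ and $\C^{2n+1}$, with horizontal distribution the kernel of $dt-\frac12\sum_j(x_j\,dy_j-y_j\,dx_j)$. Carnot groups, real or complex, are written in exponential coordinates.

We use three standard facts, valid on compact subsets of a coordinate chart. First, by \cite{NSW}, Lebesgue measure is doubling for $d$ at small scales, and for some integer $\nu$
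\begin{equation}\label{ballbox}
C^{-1}|x-y|\le d(x,y)\le C|x-y|^{1/\nu}.
\end{equation}
Second, if $\theta$ is a smooth $1$-form vanishing on $H$, then
\begin{equation}\label{vertical}
|\theta_x(y-x)|\le C\,d(x,y)^2 .
\end{equation}
Indeed, $\theta_x(y-x)=\int(\theta_x-\theta_{\gamma(t)})(\dot\gamma(t))\,dt$ along a horizontal curve $\gamma$ from $x$ to $y$.

Third, for small $\rho$ there is a smooth partition of unity $(\chi_i)$ subordinate to balls $B(z_i,2\rho)$ of bounded overlap, such that
\begin{equation}\label{partition}
|X\chi_i|\le C/\rho\qquad\mbox{for every horizontal unit vector }X.
\end{equation}
To get it, take a maximal $\rho$-separated set $(z_i)$, use the cut-off functions of \cite{GN}, and divide by their sum.

Let $H=H_1\subset H_2\subset\cdots$ be the filtration generated by brackets. Where the $H_j$ are subbundles, choose an adapted frame, holomorphic in the complex case. A dual coframe element has \emph{weight} $j$ if the corresponding vector field is in $H_j$ but not in $H_{j-1}$. Weights add under wedge products and are unchanged by conjugation. A $p$-form vanishes on $H$ exactly when its weight is at least $p+1$.

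The differential ($d$ in the real case, $\partial$ on $(p,0)$-forms in the complex case) splits as $d_0+\delta$. Here $\delta$ strictly increases weights, while $d_0$ is algebraic and preserves them. At a point $x$, $d_0$ is the Chevalley--Eilenberg differential of the graded Lie algebra $\g_x=\bigoplus_j (H_j/H_{j-1})_x$. A point is \emph{regular} if, near it, the $H_j$ are subbundles and $d_0$ has constant rank. In a connected complex manifold, one is left with regular points after removing successively two proper analytic subsets.

We consider two conditions on the Lie algebra cohomology of $\g_x$, taken over $\C$ in the complex case:
\begin{itemize}
\item[$(P_k)$] for every $p<k$, the space $H^p(\g_x)$ has only weight $p$;
\item[$(Q_{k,w})$] the space $H^k(\g_x)$ has only weights $\ge w$.
\end{itemize}

\begin{remark}\label{examples}
Condition $(P_2)$ always holds, because $H$ is bracket-generating. Contact structures in dimension $2n+1$ satisfy $(P_{n+1})$ and $(Q_{n+1,n+2})$ \cite{Rumin94}. The weight $2$ part of $H^2(\g_x)$ is dual to the kernel of the Levi map, so an injective Levi map gives $(Q_{2,3})$. By Hopf's formula, a free nilpotent Lie algebra of step $s$ satisfies $(Q_{2,s+1})$.
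\end{remark}

We now introduce the nondegeneracy condition. For $z\in\C^k$ put $q(z)=z_1^2+\dots+z_k^2$, and let $\mc N=\{|q-1|<1/2\}$. The holomorphic form
\[
\sigma=q^{-k/2}\sum_{i=1}^k(-1)^{i-1}z_i\,dz_1\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_k
\]
is closed on $\mc N$, and it restricts to the volume form of the real unit sphere.

\begin{definition}\label{essential}
Let $V$ be an open subset of a real or complex vector space. A continuous map $f:U\to V$ is \emph{$k$-essential} if there are a polynomial map $P:V\to\C^k$ (holomorphic in the complex case) and a singular $k$-chain $b$ in $U$ such that $P\circ f$ maps $\partial b$ into $\mc N$ and the period of $\sigma$ on $(P\circ f)(\partial b)$ is nonzero.
\end{definition}

A homeomorphism onto an open subset of $V$ is $k$-essential on every nonempty open set, for $2\le k\le\dim V$ (complex dimension in the complex case). Indeed, let $P$ be given by $k$ translated and rescaled coordinates, and let $b$ be the preimage of a small real $k$-disc.

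\section{Basic facts on Rumin's complex}\label{rumin}

The next lemma is Rumin's retraction \cite{Rumin99} (see also \cite{PR}). We need to know that it also works holomorphically, so we give a proof in the style of the homological perturbation lemma.

\begin{lemma}\label{retraction}
Near a regular point there is a differential operator $K$ of degree $-1$ such that $\Pi=1-dK-Kd$ does not decrease weights, and:
\begin{itemize}
\item[i)] if $H^p(\g_x)$ has only weight $p$, then $\Pi\omega=0$ for every $p$-form $\omega$ vanishing on $H$;
\item[ii)] if $H^p(\g_x)$ has only weights $\ge w$, then $\Pi\omega$ has weight $\ge w$ for every $p$-form $\omega$.
\end{itemize}
In the complex case the same holds for $(p,0)$-forms, with $\partial$ in place of $d$. Then $K$ has holomorphic coefficients and involves only holomorphic derivatives. On a Carnot group, $K$ is defined globally.
\end{lemma}

\begin{proof}
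Since $d_0$ has constant rank, we can choose in each degree and weight a complement $E_0$ of $\operatorname{im}d_0$ in $\ker d_0$, and a complement $E_1$ of $\ker d_0$. We take them holomorphic in the complex case and left-invariant on a group. Let $h$ be the inverse of $d_0:E_1\to\operatorname{im}d_0$, extended by zero on $E_0\oplus E_1$. Then $\pi=1-d_0h-hd_0$ is the projection onto $E_0\simeq H^*(\g_x)$.

The operators $h\delta$ and $\delta h$ increase weights, so they are nilpotent. Set
\[
K=h(1+\delta h)^{-1}=(1+h\delta)^{-1}h .
\]
From $d^2=d_0^2=0$ we get $\delta^2-\delta d-d\delta=0$. Hence
\[
(1+h\delta)\,\Pi\,(1+\delta h)=\pi+h(\delta^2-\delta d-d\delta)h=\pi .
\]
Thus $\Pi=(1+h\delta)^{-1}\pi(1+\delta h)^{-1}$. The outer factors do not decrease weights, and all the assertions follow.
\end{proof}

Forms have a bidegree on a complex manifold, and also on a product of two real manifolds. In both cases we write $d=d_1+d_2$ for the corresponding splitting.

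\begin{lemma}\label{split}
Let $M$ be a complex Carnot--Carath\'eodory manifold satisfying $(P_k)$ near a regular point, or a product of two real Carnot groups satisfying $(P_k)$. Near that point (globally, on groups) there is a differential operator $\mc K$ such that $\Pi=1-d\mc K-\mc Kd$ preserves bidegrees and
\begin{equation}\label{kill}
\Pi\omega=0\quad\mbox{if $\omega$ has bidegree $(p,q)$ with $p,q<k$, and }\omega|_H=0 .
\end{equation}
\end{lemma}

\begin{proof}
In the complex case, write a form as $\sum_J\omega_J\wedge d\bar z^J$ with the $\omega_J$ of type $(*,0)$. Let $K_1$ act on each $\omega_J$ as the operator of Lemma \ref{retraction}. It is linear over antiholomorphic functions, so any antiholomorphic coframe may replace the $d\bar z^j$. It also anticommutes with $\bar\partial$. Therefore
\[
\Pi_1:=1-\partial K_1-K_1\partial=1-dK_1-K_1d .
\]
Let $K_2$ and $\Pi_2$ be the conjugate operators. In the product case, let $K_i$ and $\Pi_i$ act on the $i$-th factor.

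In both cases $\Pi_1$ and $\Pi_2$ commute. Set $\Pi=\Pi_1\Pi_2$ and $\mc K=K_1+\Pi_1K_2$. If $\omega|_H=0$, each monomial of $\omega$ contains a non-horizontal factor of bidegree $(1,0)$ or $(0,1)$. By Lemma \ref{retraction} i), it is killed by $\Pi_1$ in the first case and by $\Pi_2$ in the second.
\end{proof}

\section{Analytic facts}\label{af}

In this section and the next, we fix $k\ge2$, $w>k$, and a locally $\alpha$-H\"older map $f:U\to V$ with
\begin{equation}\label{threshold}
\alpha w>k .
\end{equation}
We make the following assumptions.
\begin{itemize}
\item The source $U$ is a connected open subset of a chart of $M$, of real dimension $N$. It carries a differential operator $\Pi=1-d\mc K-\mc Kd$ which kills all $(k-1)$-forms vanishing on $H$.
\item The target $V$ is a convex chart of $M'$ satisfying $(Q_{k,w})$, on which the operator of Lemma \ref{retraction} is defined. We denote that operator by $\Pi'$.
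\item Either $w=k+1$, or $V$ is a Carnot group.
\end{itemize}
Let $\mc A$ be the space of holomorphic $(k-1)$-forms on $V$ if $M'$ is complex, and of smooth ones if $M'$ is real. For $\eta\in\mc A$, the form $d\Pi'\eta=\Pi'd\eta$ has weight at least $w$.

Fix a connected open set $U_0\Subset U$. Put $\rho_j=2^{-j}$, where $j$ will always be large. Constants may depend on $f$ and $U_0$, but not on $j$.

\begin{lemma}\label{approx}
There are smooth maps $f_j:U_0\to V$ and smooth homotopies $F_j:[0,1]\times U_0\to V$ from $f_j$ to $f_{j+1}$ such that
\[
|F_j(\tau,x)-f(x)|\le C\rho_j^\alpha ,
\]
with the following property. Let each of $v_1,\dots,v_p$ be either $\partial_\tau$ or $\rho_jX$, with $X$ a horizontal unit vector. Then for every $p$-form $\beta$ on $V$,
\begin{equation}\label{crude}
|F_j^*\beta(v_1,\dots,v_p)|\le C\,|\beta\circ F_j| .
\end{equation}
If $p=k$ and $\beta$ has weight at least $w$, then
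\begin{equation}\label{fine}
|F_j^*\beta(v_1,\dots,v_k)|\le C\rho_j^{\alpha w}\,|\beta\circ F_j| .
\end{equation}
\end{lemma}

For Euclidean sources and $w=k+1$, estimate \eqref{fine} is the one used in \cite{HMS}. Group barycenters are used in a similar way in \cite{KMX}.

\begin{proof}
Let $(\chi_{j,i})_i$ be a partition as in \eqref{partition} at scale $\rho_j$, with centers $z_{j,i}$. Consider the probability measure
\[
(1-\tau)\sum_i\chi_{j,i}(x)\,\delta_{f(z_{j,i})}+\tau\sum_i\chi_{j+1,i}(x)\,\delta_{f(z_{j+1,i})} .
\]
Near a given $x$ it has a bounded number of atoms $y_l$, with masses $p_l$. The atoms satisfy $d(y_l,y)\le Ct$, where $y=f(x)$ and $t=\rho_j^\alpha$. The derivatives of the $p_l$ along a vector $v$ as in the statement are bounded, and their sum is zero. We let $F_j(\tau,x)$ be a barycenter of this measure.

If $w=k+1$, we use the affine barycenter. Then $F_j-y$ and $dF_j(v)$ are linear combinations, with bounded coefficients, of the vectors $y_l-y$. By \eqref{ballbox} they have length $O(t)$. By \eqref{vertical}, $\theta_y(dF_j(v))=O(t^2)$ for every coframe element $\theta$ vanishing on $H'$. The same holds with $\theta_{F_j}$ in place of $\theta_y$, since $|F_j-y|\le Ct$. Each monomial of a $k$-form of weight at least $k+1$ contains such a factor $\theta$. This gives \eqref{crude} and \eqref{fine}.

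If $V$ is a Carnot group, the barycenter is the solution $g$ of
\[
\sum_lp_l\log(g^{-1}y_l)=0 .
\]
By the Campbell--Hausdorff formula, this equation determines $g$ layer by layer as a polynomial in the $p_l$ and $y_l$. The barycenter commutes with left translations and dilations. After translating by $y^{-1}$ and dilating by $1/t$, the atoms lie in a fixed bounded set. So the barycenter and its derivative along $v$ are bounded. Undoing the dilation, $d(F_j,y)\le Ct$, and the component of $dF_j(v)$ in the $m$-th layer of the left-invariant frame is $O(t^m)$. This again gives \eqref{crude} and \eqref{fine}.
\end{proof}

In particular, \eqref{threshold} and \eqref{fine} imply that for every $\eta\in\mc A$
\begin{equation}\label{horizontal}
(f_j^*d\Pi'\eta)|_H\longrightarrow0\qquad\mbox{uniformly on }U_0 .
\end{equation}
The other components of $f_j^*d\Pi'\eta$ may diverge. Applying $\Pi$ removes this divergence.

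For a test form $\chi$ of degree $N-k$ on $U_0$, let $A_j(\chi)$ be the closed Euclidean $C\rho_j^\alpha$-neighborhood of $f(\supp d\chi)$. Here $C$ is the constant of Lemma \ref{approx}.

\begin{proposition}\label{pullback}
For every $\eta\in\mc A$, the limit
\[
S(\eta)=\lim_{j\to\infty}\Pi f_j^*\,d\Pi'\eta
\]
exists in the sense of distributions on $U_0$. It is closed and depends linearly on $\eta$. There is an integer $\ell$ such that, for all large $j$ and all $\chi$,
\begin{align}
\Big|\langle S(\eta),\chi\rangle-\int\Pi f_j^*d\Pi'\eta\wedge\chi\Big|&\le C\,\|d\chi\|_{C^\ell}\sup_{A_j(\chi)}|d\Pi'\eta| ,\label{tail}\\
|\langle S(\eta),\chi\rangle|&\le C\rho_j^{1-k}\,\|d\chi\|_{C^\ell}\,\|\eta\|_{C^\ell(A_j(\chi))}.\label{local}
\end{align}
\end{proposition}

\begin{proof}
If $\gamma$ is a $(k-1)$-form, then $\Pi\gamma$ is a differential operator applied to $\gamma|_H$. Since $\Pi$ commutes with $d$, integration by parts gives
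\begin{equation}\label{parts}
\Big|\int\Pi d\gamma\wedge\chi\Big|=\Big|\int\Pi\gamma\wedge d\chi\Big|\le C\,\|d\chi\|_{C^\ell}\sup_{\supp d\chi}\big|\gamma|_H\big| .
\end{equation}
Put $\beta=d\Pi'\eta$. The homotopy formula reads
\[
f_{i+1}^*\beta-f_i^*\beta=d\gamma_i,\qquad \gamma_i=\int_0^1\iota_{\partial_\tau}F_i^*\beta\,d\tau .
\]
By \eqref{fine}, for $i\ge j$ we have on $\supp d\chi$
\[
\big|\gamma_i|_H\big|\le C\rho_i^{\alpha w-k+1}\sup_{A_j(\chi)}|\beta| .
\]
The exponent is positive. Summing \eqref{parts} over $i\ge j$ proves the existence of the limit and \eqref{tail}. The limit is closed because each $\Pi f_j^*\beta$ is closed.

Finally, apply \eqref{parts} to $\gamma=f_j^*\Pi'\eta$. By \eqref{crude}, its horizontal part is at most $C\rho_j^{1-k}\sup_{A_j(\chi)}|\Pi'\eta|$ on $\supp d\chi$. Adding \eqref{tail}, and increasing $\ell$ if necessary, gives \eqref{local}.
\end{proof}

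Estimate \eqref{local} shows that $S$ is local:
\begin{equation}\label{locality}
\mbox{if $\eta_m\to0$ in $C^\infty$ near $f(x)$, then $S(\eta_m)\to0$ near $x$.}
\end{equation}
In particular, $S(\eta)$ vanishes near $x$ if $\eta$ vanishes near $f(x)$.

\begin{proposition}\label{nonzero}
If $f$ is $k$-essential on an open set $U'\subset U_0$, then there is $\eta\in\mc A$ such that $S(\eta)$ does not vanish identically on $U'$.
\end{proposition}

\begin{proof}
Let $P$ and $b$ be as in Definition \ref{essential}, and put $W=P^{-1}(\mc N)$. We may take $b$ piecewise affine. Mollifying the current of integration over $b$ gives a test form $\chi$ on $U'$ with the following two properties. The support of $d\chi$ lies in $f^{-1}(W)$. For every closed $(k-1)$-form $\omega$ defined near that support and near $\partial b$,
\[
\int\omega\wedge d\chi=\pm\int_{\partial b}\omega ,
\]
provided the domain of $\omega$ contains a fixed compact neighborhood $L\subset f^{-1}(W)$ of $\partial b$ in which the mollification takes place.

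Expand $q^{-k/2}$ in powers of $q-1$. The partial sums give polynomial forms $\sigma_m$ which converge to $\sigma$ in $C^\infty(\mc N)$. Put $\eta_m=P^*\sigma_m\in\mc A$. On $W$ the forms $\Pi'\eta_m$ converge in $C^\infty$ to $\Pi'P^*\sigma$. This limit is closed and cohomologous to $P^*\sigma$. Hence $d\Pi'\eta_m\to0$ on compact subsets of $W$.

Fix $j$ so large that $A_j(\chi)\subset W$ and that $f_j$ is homotopic to $f$ as a map $L\to W$. By \eqref{tail},
\[
\lim_{m\to\infty}\langle S(\eta_m),\chi\rangle=\pm\int\Pi f_j^*\Pi'P^*\sigma\wedge d\chi=\pm\int_{\partial b}f_j^*P^*\sigma .
\]
The last equality holds because $\Pi$ changes a closed form by an exact one. Up to sign, the right-hand side is the nonzero period of Definition \ref{essential}.
\end{proof}

\section{Main algebraic step}\label{algebraic}

We first show that the forms $S(\eta)$ are much more regular than $f$.

\begin{proposition}\label{type}
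Let $\Pi$ be the operator of Lemma \ref{split}. Then
\[
S(\eta)=S_1(\eta)+S_2(\eta),
\]
where $S_1(\eta)$ has bidegree $(k,0)$, $S_2(\eta)$ has bidegree $(0,k)$, and
\[
d_2S_1(\eta)=0,\qquad d_1S_2(\eta)=0 .
\]
In particular, if $M$ is complex, then $S_1(\eta)$ is holomorphic and $S_2(\eta)$ is antiholomorphic.
\end{proposition}

\begin{proof}
Let $p+q=k$ with $p,q\ge1$, so that $p,q<k$. By \eqref{kill}, the $(p,q)$-component of $\Pi f_j^*d\Pi'\eta$ is a fixed differential operator applied to $(f_j^*d\Pi'\eta)|_H$. By \eqref{horizontal}, it tends to zero in the sense of distributions. So only the two extreme bidegrees survive in $S(\eta)$.

Since $k\ge2$, the bidegrees $(k,1)$ and $(1,k)$ are different. The corresponding components of $dS(\eta)=0$ are the two stated equations. A distribution annihilated by $\bar\partial$ is a holomorphic function, which gives the last assertion.
\end{proof}

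For a smooth map one would now recover $\varphi\circ f$ as a quotient of pulled-back forms. At our level of regularity, $S(\varphi\eta)$ need not a priori equal $(\varphi\circ f)S(\eta)$. However, $\eta\mapsto S(\eta)(x)$ is a functional of bounded order supported at $f(x)$, and this is enough. The idea is the classical one of finding the support of a finitely supported distribution from a linear recurrence among its moments.

\begin{lemma}\label{relation}
Suppose that $S(\eta)$ is smooth for every $\eta\in\mc A$. There is an integer $m$ with the following property. If $\varphi$ is a coordinate function on $V$ (holomorphic if $M'$ is complex) and $\zeta=\varphi\circ f$, then for all $\eta\in\mc A$
\begin{equation}\label{polynomial}
\sum_{i=0}^m\binom mi(-\zeta)^{m-i}\,S(\varphi^i\eta)=0\qquad\mbox{on }U_0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $m$ such that
\[
\alpha(m-\ell)>k-1+\nu(N+\ell+1),
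\]
with $\nu$ as in \eqref{ballbox}. Fix $x_0\in U_0$ and put $\eta'=(\varphi-\zeta(x_0))^m\eta$. By linearity, it suffices to prove that $S(\eta')(x_0)=0$.

Let $\chi_j$ be a constant $(N-k)$-form multiplied by a standard bump function of integral $1$, supported in the Euclidean ball of center $x_0$ and radius $\rho_j^\nu$. Then
\[
\|d\chi_j\|_{C^\ell}\le C\rho_j^{-\nu(N+\ell+1)} .
\]
By \eqref{ballbox}, the support of $\chi_j$ lies within Carnot--Carath\'eodory distance $C\rho_j$ of $x_0$. So $A_j(\chi_j)$ lies within Euclidean distance $C\rho_j^\alpha$ of $f(x_0)$. Since $\eta'$ vanishes to order $m$ at $f(x_0)$,
\[
\|\eta'\|_{C^\ell(A_j(\chi_j))}\le C\rho_j^{\alpha(m-\ell)} .
\]
By \eqref{local} and the choice of $m$, we get $\langle S(\eta'),\chi_j\rangle\to0$. The constant form is arbitrary and $S(\eta')$ is continuous. Hence $S(\eta')(x_0)=0$.
\end{proof}

\begin{lemma}\label{roots}
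Let $\zeta$ be a continuous function on a connected open set. Suppose that $R(x,\zeta(x))=0$, where $R(x,t)=\sum_{i\le m}a_i(x)t^i$.
\begin{itemize}
\item[i)] If the $a_i$ are holomorphic and $a_m\not\equiv0$, then $\zeta$ is holomorphic.
\item[ii)] If the $a_i$ are smooth and $a_m$ does not vanish, then $\zeta$ is smooth on some nonempty open subset.
\end{itemize}
\end{lemma}

\begin{proof}
i) The holomorphic functions on a connected set form an integral domain. Take the square-free part of $R$ over its field of fractions, and clear denominators. Outside a proper analytic subset, $\zeta$ is a simple root of the resulting polynomial. There it is holomorphic, by continuity and the implicit function theorem. Riemann's extension theorem concludes the proof.

ii) Let $i$ be the largest integer such that $\partial_t^iR(x,\zeta(x))$ vanishes on some nonempty open set. Then $i<m$, and $\partial_t^{i+1}R(x,\zeta(x))\ne0$ at some point of that set. Apply the implicit function theorem to $\partial_t^iR$ at this point.
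\end{proof}

\begin{theorem}\label{rigid}
In the setting of Section \ref{af}, assume that $M$ and $M'$ are complex and that $\Pi$ is the operator of Lemma \ref{split}. If $f$ is $k$-essential, then it is holomorphic or antiholomorphic on $U$.

In particular, let $U\subset\hc n$ be connected and let $\alpha>(n+1)/(n+2)$. Every $(n+1)$-essential, locally $\alpha$-H\"older map $U\to\hc n$ is holomorphic or antiholomorphic.
\end{theorem}

\begin{proof}
Take $U_0$ containing the chain $b$ of Definition \ref{essential}. By Proposition \ref{nonzero}, there is $\eta$ with $S(\eta)\not\equiv0$. By Proposition \ref{type}, Lemma \ref{relation} applies.

Suppose first that $S_1(\eta)\not\equiv0$. Choose a coefficient of $S_1(\eta)$ in holomorphic coordinates that is not identically zero, and take the corresponding coefficient in \eqref{polynomial}. This is a polynomial equation for $\zeta$ with holomorphic coefficients, whose leading coefficient is not identically zero. By Lemma \ref{roots} i), $\zeta$ is holomorphic. This applies to each coordinate $\varphi$, so $f$ is holomorphic on $U_0$.

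If $S_2(\eta)\not\equiv0$, the same argument shows that $f$ is antiholomorphic on $U_0$. An essential map is not constant, so the two cases exclude each other. Now let $U_0$ exhaust $U$.

For the last assertion take $k=n+1$ and $w=n+2$, and use Remark \ref{examples}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the three cases we take, respectively,
\[
(k,w)=(n+1,n+2),\qquad(2,3),\qquad(2,s+1).
\]
The hypothesis on $\alpha$ is then \eqref{threshold}.

By Remark \ref{examples}, there are open sets $M_0\subset M$ and $M_0'\subset M'$ consisting of regular points, on which $(P_k)$ and $(Q_{k,w})$ hold respectively. Each is obtained by removing successively finitely many proper analytic subsets. In case ii) we use that the Levi map is injective outside a proper analytic subset.

Put $\Omega=M_0\cap f^{-1}(M_0')$. The set $f(\Omega)$ is obtained from the connected open set $f(M_0)$ by removing proper analytic subsets. So $\Omega$ is connected.

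Each point of $\Omega$ has a neighborhood $U$ satisfying the assumptions of Section \ref{af}, with $\Pi$ given by Lemma \ref{split}. In case iii) we take for $V$ the whole group. Since $f$ is a homeomorphism, it is $k$-essential on $U$. By Theorem \ref{rigid}, $f$ is holomorphic or antiholomorphic on $U$. It cannot be both on an open set, so the same alternative holds throughout $\Omega$. After conjugating the complex structure of $M$ if necessary, $f$ is holomorphic on $\Omega$.

Repeated use of Riemann's extension theorem shows that $f$ is holomorphic on $f^{-1}(M_0')$. Being injective, it is biholomorphic onto $M_0'$. The same theorem, applied to $f^{-1}$, shows that $f^{-1}$ is holomorphic on $M'$. Hence $f$ is biholomorphic.

Finally, suppose that $\alpha>1/2$. Let $\gamma$ be a smooth horizontal curve, put $y=f(\gamma(0))$, and let $\theta$ vanish on $H'$. By \eqref{vertical},
\[
\theta_y\big(f(\gamma(t))-y\big)=O(|t|^{2\alpha})=o(t).
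\]
Thus $df(H)\subset H'$. It follows that $f$ is locally Lipschitz for the Carnot--Carath\'eodory distances.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
When $H$ and $H'$ have the same rank, the inclusion $df(H)\subset H'$ is an equality. This proves i), since the holomorphic contact automorphisms of $\C P^{2n+1}$ form $PSp_{2n+2}(\C)$.

In ii), $f$ preserves the filtrations generated by $H$ and $H'$. At any point it therefore induces an isomorphism of the graded Lie algebras, which is complex linear or antilinear.

For the last assertion, consider the free complex nilpotent Lie algebra of rank $3$ and step $3$. Its third layer has dimension $8$. Its quotients by $4$-dimensional subspaces of that layer have injective Levi maps, and they are parametrized by a Grassmannian of complex dimension $16$. Their isomorphism classes are the orbits of $PGL_3(\C)$, which have dimension at most $8$. So there are uncountably many classes, even up to conjugation.
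\end{proof}

\section{Final remarks}\label{final}

The same method applies to some real distributions. We begin with products. Their rigidity was proved for Sobolev maps in \cite{KMX}.

\begin{theorem}\label{products}
Let $\alpha>(n+1)/(n+2)$.
\begin{itemize}
\item[i)] Let $U_1,U_2\subset\he n$ be connected open sets. Up to exchanging the factors, every locally $\alpha$-H\"older homeomorphism of $U_1\times U_2$ onto an open subset of $\he n\times\he n$ has the form $(x_1,x_2)\mapsto(g_1(x_1),g_2(x_2))$.
\item[ii)] There is no locally $\alpha$-H\"older homeomorphism from an open subset of $\he n\times\he n$ onto an open subset of $\hc n$.
\item[iii)] No locally $\alpha$-H\"older map from a connected open subset of $\hc n$ to $\he n$ is $(n+1)$-essential. In particular, there is no such homeomorphism onto an open subset of $\he n\times\he n$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $k=n+1$ and $w=n+2$, with $\Pi$ as in Lemma \ref{split}.

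To prove i) and ii), let $g$ be one of the two components of the map in i), or the map in ii) restricted to a connected product. In both cases $g$ is $k$-essential on every open subset. We claim that $g$ depends on only one of the two variables.

We work on $U_0=B_1\times B_2$, with the $B_i$ connected and relatively compact, and with the operator $S$ associated with $g$. By Proposition \ref{type}, $S_1(\eta)$ does not depend on $x_2$, and $S_2(\eta)$ does not depend on $x_1$.

Suppose that $y=g(x_1,x_2)$ and $y'=g(x_1,x_2')$ are distinct. Choose an affine function $\varphi$, holomorphic if the target is complex, with $\varphi(y)=0$ and $\varphi(y')=1$. By Runge's theorem, there are polynomials $p_m$ converging to $0$ on a disc around $0$ and to $1$ on a disc around $1$. Write
\[
S_1(\eta)=S_1\big(p_m(\varphi)\eta\big)+S_1\big((1-p_m(\varphi))\eta\big).
\]
By \eqref{locality}, the first term tends to zero near $(x_1,x_2)$, and the second tends to zero near $(x_1,x_2')$. Both terms are independent of the second variable. So $S_1(\eta)=0$ near $\{x_1\}\times B_2$.

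Let $O_1$ be the open set of those $x_1$ for which $g(x_1,\cdot)$ is not constant, and define $O_2$ symmetrically. We have shown that $S(\eta)=0$ on $O_1\times O_2$ for every $\eta$. By Proposition \ref{nonzero}, $O_1$ or $O_2$ is empty. Since $g$ is not constant on any open set, the same alternative holds for all members of an exhaustion. This proves the claim.

In i), injectivity forces the two components to depend on different variables. In ii), the claim contradicts injectivity.

For iii), suppose that the map is essential, and hence not constant, on $U_0$. By Proposition \ref{type}, $S(\eta)$ is real-analytic for every smooth $\eta$. If the support of $\eta$ is small enough, it misses the image of some nonempty open subset of $U_0$. Then $S(\eta)$ vanishes on that subset by \eqref{locality}, and so on all of $U_0$. A partition of unity gives $S=0$, which contradicts Proposition \ref{nonzero}.
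\end{proof}

Next, call a real distribution $H$ of rank $4$ on a $6$-manifold \emph{elliptic} if there are locally complex $1$-forms $\omega^1,\omega^2,\theta$ which, together with their conjugates, form a coframe, and which satisfy
\[
H=\ker\theta,\qquad d\theta\equiv\omega^1\wedge\omega^2\pmod{\theta,\bar\theta}.
\]
Equivalently, the quadratic form $\lambda\mapsto(d\lambda\wedge d\lambda)|_H$ on the annihilator of $H$ is definite. This is an open condition. All tangent cones of an elliptic distribution are isomorphic to $\hc1$. Examples of spaces that are not quasiconformally equivalent to their tangent cone are known \cite{LOW}. We obtain a H\"older statement.

\begin{theorem}\label{elliptic}
Let $H$ be an elliptic distribution on $M$, and let $\alpha>2/3$. A locally $\alpha$-H\"older homeomorphism from an open subset of $M$ onto an open subset of $\hc1$ is, on a dense open set, a diffeomorphism carrying $H$ to the horizontal distribution of $\hc1$. For a generic elliptic distribution, no such homeomorphism exists.
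\end{theorem}

\begin{proof}
We work on an arbitrary small open set. Take $k=2$ and $w=3$, and let $\Pi$ be the real operator of Lemma \ref{retraction}. Since $\Pi$ does not decrease weights, \eqref{horizontal} shows that $T=S(\eta)$ vanishes on $H$. Write
\[
T=\theta\wedge a+\bar\theta\wedge b+c\,\theta\wedge\bar\theta ,
\]
where $a$ and $b$ are combinations of the $\omega^i$ and $\bar\omega^i$ with distributional coefficients. We show that $T$ is smooth.

Let $Z_1,Z_2,Z_0$ be dual to $\omega^1,\omega^2,\theta$. Modulo $\theta$ and $\bar\theta$, the equation $dT=0$ reads
\[
\omega^1\wedge\omega^2\wedge a+\bar\omega^1\wedge\bar\omega^2\wedge b=0 .
\]
Hence $a=\sum a_i\omega^i$ and $b=\sum b_i\bar\omega^i$. Now take the coefficients of $\theta\wedge\bar\omega^j\wedge\omega^i$, $\bar\theta\wedge\omega^j\wedge\bar\omega^i$ and $\theta\wedge\bar\omega^1\wedge\bar\omega^2$ in $dT=0$. They express
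\[
\bar Z_ja_i,\qquad Z_jb_i\quad(i,j=1,2),\qquad c
\]
as linear combinations of the $a_l$ and $b_l$ with smooth coefficients. Moreover $[Z_1,Z_2]\equiv-Z_0$ modulo horizontal fields. So $\bar Z_0a_i$ and $Z_0b_i$ are combinations of the $a_l$, the $b_l$ and their first horizontal derivatives.

The resulting first-order system for $(a,b)$ has injective symbol at every real covector $\xi\ne0$. If $\xi|_H\ne0$, this follows from the equations with $j=1,2$. If $\xi|_H=0$, it follows from those involving $Z_0$ and $\bar Z_0$. Hence $T$ is smooth, by elliptic regularity.

By Proposition \ref{nonzero}, some coefficient of some $S(\eta)$ is nonzero on an open set. Apply Lemma \ref{relation} and Lemma \ref{roots} ii) successively to the three coordinates of $\hc1$. This shows that $f$ is smooth on a smaller open set. Its image has positive measure, so $df$ is invertible somewhere, by Sard's theorem. As in Section \ref{proof}, $df$ maps $H$ into the horizontal distribution, and the two have equal ranks. This proves the first assertion.

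The $r$-jets at a point of rank $4$ distributions form a manifold of dimension $8\binom{r+6}6$. The jets of those locally equivalent to $\hc1$ form one orbit of the group of $(r+1)$-jets of diffeomorphisms fixing the point. This group has dimension less than $6\binom{r+7}6$. For large $r$ the orbit has codimension greater than $6$. By Thom's transversality theorem, a generic distribution is nowhere locally equivalent to $\hc1$.
\end{proof}

We end with the optimality of the exponent $2/3$.

\begin{proposition}\label{optimal}
\begin{itemize}
\item[i)] For every $\alpha<2/3$ there is a $2$-essential $\alpha$-H\"older map from a ball of $\hc1$ to $\hc1$ which is neither holomorphic nor antiholomorphic.
\item[ii)] Proper, locally $\alpha$-H\"older maps $\hc1\to\he1\times\he1$ of degree one exist if $\alpha<2/3$, and do not exist if $\alpha>2/3$.
\end{itemize}
\end{proposition}

\begin{proof}
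i) The inclusion $\he1\subset\hc1$ is Lipschitz. The map
\[
(x,y,t)\mapsto(\operatorname{Re}x,\operatorname{Re}y,0)\in\he1\subset\hc1
\]
is $2$-essential on a ball centered at the origin. So is every map uniformly close to it. By Theorem \ref{WY} i), there is such a map which is $\alpha$-H\"older and has values in $\he1$. It is nonconstant and has real components, so it is neither holomorphic nor antiholomorphic.

ii) For $\alpha<2/3$, compose the identity $\hc1\to\R^6$, which is locally Lipschitz, with the product of two maps from Theorem \ref{WY} ii).

Conversely, a proper map of degree one induces a surjection $H_1(f^{-1}(W))\to H_1(W)$ for every open set $W$ in the target, by Poincar\'e duality. Every cycle in $\hc1$ bounds. So the first component of such a map is $2$-essential, and Theorem \ref{products} iii) gives $\alpha\le2/3$.
\end{proof}

\begin{remark}
For homeomorphisms, Theorem \ref{main} fails when $\alpha\le1/2$ in case i), and when $\alpha\le1/s$ in case iii). Indeed, by \cite{NSW}, every diffeomorphism is then locally $\alpha$-H\"older. The exponents between these values and those of Theorem \ref{main} are not treated here.
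\end{remark}

\begin{thebibliography}{99}

\bibitem{BFP} A. Baldi, B. Franchi and P. Pansu, \emph{Gagliardo--Nirenberg inequalities for differential forms in Heisenberg groups}, Math. Ann. \textbf{365} (2016), 1633--1667.

\bibitem{BKP} Z. Balogh, A. Kozhevnikov and P. Pansu, \emph{H\"older maps from Euclidean spaces to Carnot groups}, arXiv:2508.16180.

\bibitem{GN} N. Garofalo and D.-M. Nhieu, \emph{Lipschitz continuity, global smooth approximations and extension theorems for Sobolev functions in Carnot--Carath\'eodory spaces}, J. Anal. Math. \textbf{74} (1998), 67--97.

\bibitem{Gromov} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian geometry, Progr. Math. \textbf{144}, Birkh\"auser, 1996, 79--323.

\bibitem{HMS} P. Haj{\l}asz, J. Mirra and A. Schikorra, \emph{H\"older continuous mappings, differential forms and the Heisenberg groups}, arXiv:2503.11506.

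\bibitem{KMX} B. Kleiner, S. M\"uller and X. Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

\bibitem{LOW} E. Le Donne, A. Ottazzi and B. Warhurst, \emph{Ultrarigid tangents of sub-Riemannian nilpotent groups}, Ann. Inst. Fourier \textbf{64} (2014), 2265--2282.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{Pansu89} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. \textbf{129} (1989), 1--60.

\bibitem{Pansu20} P. Pansu, \emph{On the quasisymmetric H\"older-equivalence problem for Carnot groups}, Ann. Fac. Sci. Toulouse Math. \textbf{29} (2020), 951--969.

\bibitem{PR} P. Pansu and M. Rumin, \emph{On the $\ell^{q,p}$ cohomology of Carnot groups}, arXiv:1802.07618.

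\bibitem{RR} H. M. Reimann and F. Ricci, \emph{The complexified Heisenberg group}, in: Proceedings on Analysis and Geometry (Novosibirsk, 1999), Novosibirsk, 2000, 465--480.

\bibitem{Rumin94} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.

\bibitem{Rumin99} M. Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 985--990.

\bibitem{WY} S. Wenger and R. Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\bibitem{Zust} R. Z\"ust, \emph{Some results on maps that factor through a tree}, Anal. Geom. Metr. Spaces \textbf{3} (2015), 73--92.

\end{thebibliography}

\end{document}
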